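\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dg}{\operatorname{dg}}
\newcommand{\db}{\operatorname{db}}
\newcommand{\hd}{\operatorname{dh}}
\newcommand{\pten}{\mathbin{\widehat{\otimes}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Infinite global dimension for C*-algebras]{Infinite global dimension for C*-algebras that are not scattered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The global dimension of a Banach algebra is the supremum of the homological dimensions of its Banach modules. Helemskii showed that it is at least $2$ for every infinite-dimensional commutative C*-algebra, but its value for $C[0,1]$ has remained unknown. We prove that it is infinite for every C*-algebra containing a self-adjoint element with uncountable spectrum, and we compute it for $C(K)$ whenever $K$ is compact and metrizable. The proof localizes the nontriviality of a coherent family on a single chain, resembling an idea from the set theory of derived limits.
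\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the homology of Banach algebras, and in particular two of its numerical invariants. The \emph{global dimension} $\dg A$ measures how long the projective resolutions of Banach $A$-modules have to be. The \emph{bidimension} $\db A \geq \dg A$ is the supremum of the degrees in which $A$ has nonzero continuous Hochschild cohomology with coefficients in some Banach bimodule.

Both are hard to compute even for familiar algebras. Amenability disposes of dual coefficient modules, but not of the others. The problem of finding these numbers for $C[0,1]$ and other standard C*-algebras goes back to Helemskii's work of the 1970s (see \cite{Hel89, Hel94} for this circle of questions). Most of what is known concerns the value $2$:

\begin{enumerate}
\item $\dg A \geq 2$ for every commutative Banach algebra with infinite spectrum. This is Helemskii's global dimension theorem (\cite{Hel89}).
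\item $\dg C(K) = \db C(K) = 2$ if $K$ is an infinite compact metrizable space of finite Cantor--Bendixson height (see \cite{Tab}).
\item The lower bound $2$ holds for several classes of noncommutative C*-algebras (\cite{Lyk, Ari}).
\end{enumerate}

Infinite values have been obtained in settings of a different kind:

\begin{enumerate}
\setcounter{enumi}{3}
\item There is a nonmetrizable compact space $K$ with $\dg C(K) = \infty$ (\cite{Mor}).
\item $\dg L^1(G) = \infty$ for every noncompact amenable group $G$ (\cite{She}).
\end{enumerate}

As far as we know, it has been open whether any separable commutative C*-algebra has global dimension, or bidimension, greater than $2$. We prove the following.

\begin{maintheorem}
Let $A$ be a C*-algebra containing a self-adjoint element with uncountable spectrum. Then some $*$-representation of $A$ on a Hilbert space has infinite homological dimension as a Banach $A$-module. In particular, $\dg A = \db A = \infty$.
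\end{maintheorem}

The hypothesis says that $A$ is not \emph{scattered} (\cite{Jen, Hur}). It holds for $C[0,1]$ and for all infinite-dimensional von Neumann algebras, such as $\ell_\infty$ and $\mathcal{B}(\ell_2)$. It also holds for all C*-algebras not of type I, and hence for all infinite-dimensional simple unital ones. A variant of the argument handles scattered compact spaces of infinite height, and so completes the picture for metrizable spaces.

\begin{corollary}\label{cor:metrizable}
Let $K$ be a nonempty compact metrizable space. Then
\[
\dg C(K) = \db C(K) =
\begin{cases}
0 & \text{if $K$ is finite,}\\
2 & \text{if $K$ is infinite and $K^{(D)} = \emptyset$ for some $D<\omega$,}\\
\infty & \text{otherwise.}
\end{cases}
\]
\end{corollary}

We also show that the algebra of compact operators has infinite bidimension. All of this concerns Helemskii's relative theory, in which every Banach space is projective over $\mathbb{C}$. It should not be confused with the homological dimensions of Banach spaces studied in \cite{CCG, LHS}.

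The strategy has a parallel in work of Casarosa \cite{Cas} on the derived limits of an inverse system indexed by ${}^\omega\omega$. Their nonvanishing had previously been proved along a scale, that is, a cofinal chain. Casarosa saw that an unbounded chain can be used instead. One considers a coherent family on the whole index set, asks that its restriction to the chain be nontrivial already, and carries this stronger property through an induction on the degree (see \cite{CLH, Ban} for later developments).

Our indices are probability measures on the unitary group of $A$. The analogue of a scale would be a sequence of such measures that is asymptotically invariant under every unitary, and in general there is none. We use the Ces\`aro averages of the powers of one unitary. This chain is far from cofinal, but it is unbounded in the sense that the families it indexes eventually leave each fixed finite-dimensional subspace. We call this property \emph{escaping}, and it is what the induction preserves. Unlike in \cite{Cas}, no guessing principle is involved.

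Several ingredients are borrowed. Trivializing a cocycle with values in a dual space by a weak* limit is Johnson's technique \cite{Joh}. Repeating this down a resolution to exclude finite length is the mechanism behind (5). The obstacle in our case is that free modules over a C*-algebra are usually not dual spaces. We get around it by mapping the bar resolution to a complex of multilinear forms on $c_0$, using operator products of the kind familiar from \cite{CS}.

After the preliminaries, Section 3 turns a resolution of finite length into a system of families indexed by a chain. Section 4 shows, by induction on the degree, that such families cannot all escape. In Section 5 we find a module for which they do, which proves the Main Theorem. Section 6 treats scattered algebras, and the appendix recalls the proof of (2).

\section{Preliminaries and notation}

Scalars are complex and $\pten$ is the projective tensor product. Unless otherwise stated, C*-algebras are unital, and a \emph{module} is a unital Banach left module with $\|ax\| \leq \|a\|\|x\|$. Nothing is lost, since the dimensions of a nonunital algebra are by definition those of its unitization. Our reference for this section is \cite{Hel89}.

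\begin{definition}
A module is \emph{projective} if it is a module direct summand of $A \pten E$ for some Banach space $E$. A resolution is \emph{admissible} if it has a bounded linear contracting homotopy. The \emph{homological dimension} $\hd_A X$ is the least length of an admissible projective resolution of $X$. We let $\dg A = \sup_X \hd_A X$, and we let $\db A$ be the homological dimension of $A$ as a bimodule.
\end{definition}

The \emph{bar resolution} of $X$ is given by $B_{-1}(X) = X$ and
\[
B_j(X) = A^{\pten (j+1)} \pten X, \qquad \partial = \sum_{i=0}^{j} (-1)^i \partial_i : B_j(X) \to B_{j-1}(X).
\]
Here $A$ acts on the first factor, and $\partial_i$ multiplies the factors in positions $i$ and $i+1$, counting from $0$. It is an admissible projective resolution. For $X = A$ it is also an admissible projective resolution of bimodules.

\begin{definition}
An \emph{$n$-truncation} of $X$ is a sequence of bounded module maps $\theta_j : B_j(X) \to B_j(X)$, for $-1 \leq j \leq n+1$, such that $\theta_{-1} = \mathrm{id}$, $\partial\theta_j = \theta_{j-1}\partial$ for $j \geq 0$, and $\theta_{n+1} = 0$.
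\end{definition}

\begin{lemma}\label{lem:truncation}
If $\hd_A X \leq n$, then $X$ has an $n$-truncation. If $\db A \leq n$, then $A$ has an $n$-truncation consisting of bimodule maps.
\end{lemma}

\begin{proof}
Let $P_\bullet$ be an admissible projective resolution of length at most $n$. The comparison theorem gives chain maps $B_\bullet(X) \to P_\bullet \to B_\bullet(X)$ over the identity of $X$, and we take their composite. The same argument applies to bimodules.
\end{proof}

We will also use a bounded form of the Roos complex of the chain $\omega$. For $s = \{s_0 < \dots < s_j\} \subseteq \omega$, write $s^i = s \setminus \{s_i\}$.

\begin{definition}
For $j \geq -1$, a \emph{$j$-family} in a Banach space $Z$ is a bounded function $\Phi : [\omega]^{j+1} \to Z$. Thus a $(-1)$-family is a single vector $\Phi_\emptyset$. The coboundary of $\Phi$ is the $(j+1)$-family
\[
(\delta\Phi)_s = \sum_{i=0}^{j+1} (-1)^i \Phi_{s^i}.
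\]
We say that $\Phi$ is \emph{coherent} if $\delta\Phi = 0$, and that $\Psi$ \emph{trivializes} $\Phi$ if $\delta\Psi = \Phi$.
\end{definition}

Throughout, $\mathcal{U}$ is a nonprincipal ultrafilter on $\omega$, and $\one_m \in c_0$ is the characteristic function of $[0,m)$.

\section{The bar resolution and its relatives}

An \emph{average} is a finitely supported probability measure on the unitary group of $A$. Every tuple $\vec\nu = (\nu^0, \dots, \nu^j)$ of averages defines an operator $\sigma_{\vec\nu} : X \to B_j(X)$ by
\[
\sigma_{\vec\nu}\, x = \int u_0 \otimes u_0^* u_1 \otimes \dots \otimes u_{j-1}^* u_j \otimes u_j^* x \; d\nu^0(u_0) \cdots d\nu^j(u_j).
\]
We will only look at the restriction of this family of operators to one sequence $\langle \nu_l \mid l<\omega\rangle$ of averages, which we call the \emph{chain}. We write $\sigma_s$ for the operator attached to $(\nu_{s_0}, \dots, \nu_{s_j})$, and $\sigma_\emptyset = \mathrm{id}$. For a unitary $w$, let $w\nu$ denote the left translate of $\nu$.

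\begin{lemma}\label{lem:sigma}
For every nonempty $s$ we have $\|\sigma_s\| \leq 1$ and $\partial\sigma_s = \sum_i (-1)^i \sigma_{s^i}$. Moreover, for every unitary $w \in A$,
\[
\|w\sigma_s - \sigma_s w\| \leq \sum_{l \in s} \|w\nu_l - \nu_l\|_1 .
\]
\end{lemma}

\begin{proof}
The bound on the norm is clear. The face $\partial_i$ cancels $u_i$ against $u_i^*$, so $\partial_i \sigma_s = \sigma_{s^i}$. The operator $w\sigma_s w^*$ is obtained from $\sigma_s$ by replacing each $\nu_l$ with $w\nu_l$. The $\ell_1$-distance between two products of probability measures is at most the sum of the distances between their factors.
\end{proof}

Given an $n$-truncation $\theta$ of $X$ and a unit vector $\xi \in X$, we put
\[
z_s = \theta_j \sigma_s \xi \in B_j(X) \qquad (|s| = j+1 \leq n+2).
\]
Then
\begin{equation}\label{eq:z}
z_\emptyset = \xi, \qquad \partial z_s = \sum_i (-1)^i z_{s^i} \ \text{ for } s \neq \emptyset, \qquad z_s = 0 \ \text{ for } |s| = n+2.
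\end{equation}

We want to move these identities to a complex of dual spaces. Let $F_{-1} = \mathbb{C}$, and for $j \geq 0$ let $F_j$ be the Banach space of bounded $(j+1)$-linear forms on $c_0$. For $f \in F_j$ and $0 \leq i \leq j$, define $\partial_i f \in F_{j-1}$ by inserting $\one_m$ as the argument in position $i$ and letting $m \to \infty$. The limit exists because $c_0^* = \ell_1$, and $\|\partial_i f\| \leq \|f\|$. Let $\partial = \sum_i (-1)^i \partial_i$.

\begin{lemma}\label{lem:complex}
$F_\bullet$ is a complex, that is, $\partial\partial = 0$.
\end{lemma}

\begin{proof}
The simplicial identities reduce to the equality
\[
\lim_m \lim_{m'} \beta(\one_m, \one_{m'}) = \lim_{m'} \lim_m \beta(\one_m, \one_{m'})
\]
for bounded bilinear forms $\beta$ on $c_0$. Both sides are continuous in $\beta$, and they agree when $\beta$ depends on finitely many coordinates. Such forms are norm dense, since every operator $c_0 \to \ell_1$ is compact (Pitt's theorem, \cite[Proposition 2.c.3]{LT}).
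\end{proof}

Now suppose that we are also given:
\begin{itemize}
\item a Hilbert space $H$ with a unital $*$-representation of $A$;
\item a contractive module map $\iota : X \to H$ with $\|\iota\xi\| = 1$;
\item orthogonal projections $0 = E_0 \leq E_1 \leq \cdots$ on $H$.
\end{itemize}
For $\tau \in c_0$ let $T_\tau = \sum_m \tau(m)(E_{m+1} - E_m)$, so that $\|T_\tau\| \leq \|\tau\|$ and $T_{\one_m} = E_m$. For $\vec\tau = (\tau_0, \dots, \tau_j)$ define a module map $\Gamma_{\vec\tau} : B_j(X) \to H$ by
\[
\Gamma_{\vec\tau}(a_0 \otimes \dots \otimes a_j \otimes x) = a_0 T_{\tau_0} a_1 T_{\tau_1} \cdots a_j T_{\tau_j} \iota x .
\]
Its norm is at most $\prod_i \|\tau_i\|$. The \emph{associated families} are given by $\Phi_\emptyset = 1$ and
\[
\Phi_s(\vec\tau) = \langle \Gamma_{\vec\tau}\, z_s, \iota\xi \rangle \qquad (1 \leq |s| = j+1 \leq n+1).
\]
Thus $\Phi_s \in F_j$ and $\|\Phi_s\| \leq \|\theta_j\|$.

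Let $H_0$ be the closure of the union of the ranges of the $E_m$. We say that the projections \emph{exhaust} $z \in B_j(X)$ if $z$ is in the closed span of the tensors $a_0 \otimes \dots \otimes a_j \otimes x$ with $a_i H_0 \subseteq H_0$ for all $i$ and $\iota x \in H_0$. This is automatic if $H_0 = H$.

\begin{proposition}\label{prop:transfer}
Suppose that the projections exhaust $z_s$ whenever $1 \leq |s| \leq n+1$. Then $\partial\Phi_s = \sum_i (-1)^i \Phi_{s^i}$ for all such $s$, and $\sum_i (-1)^i \Phi_{s^i} = 0$ whenever $|s| = n+2$.
\end{proposition}

\begin{proof}
Define bounded operators $\rho : B_j(X) \to F_j$ by $\rho(z)(\vec\tau) = \langle \Gamma_{\vec\tau} z, \iota\xi\rangle$ for $j \geq 0$, and by $\rho(x) = \langle \iota x, \iota\xi\rangle$ for $j = -1$. Then $\Phi_s = \rho(z_s)$.

Let $z$ be a tensor as in the definition of exhaustion. All the vectors met in computing $\Gamma_{\vec\tau} z$ lie in $H_0$, where $E_m$ tends strongly to the identity. Taking $\tau_i = \one_m$ and letting $m \to \infty$ therefore deletes $T_{\tau_i}$ from the product. This says that $\partial_i \rho(z) = \rho(\partial_i z)$. By continuity, $\partial\rho(z) = \rho(\partial z)$ for every exhausted $z$. Now apply $\rho$ to \eqref{eq:z}.
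\end{proof}

Everything above also makes sense for a finite chain $\langle \nu_l \mid l \leq D\rangle$ and sets $s \subseteq [0,D]$. We close the section with the estimate that will be used to verify escaping.

\begin{definition}
Let $p, q \geq 1$. A nonempty tuple $\vec\tau$ from the unit ball of $c_0$ is a \emph{$(p,q)$-test} if one of its entries vanishes outside $[0,p)$ and each of the other entries is constant on $[0,q)$.
\end{definition}

\begin{lemma}\label{lem:estimate}
Let $Q$ be an orthogonal projection on $H$ that commutes with $A$ and with $E_m$ for all $m \geq q$. Then $\|Q\Gamma_{\vec\tau}\| \leq \|Q E_p\|$ for every $(p,q)$-test $\vec\tau$.
\end{lemma}

\begin{proof}
Let $\tau_i$ be the entry that vanishes outside $[0,p)$, so that $T_{\tau_i} = E_p T_{\tau_i}$. If $\tau$ is any of the other entries, then
\[
T_\tau = \tau(0)E_q + \sum_{m \geq q} \tau(m)(E_{m+1} - E_m)
\]
commutes with $Q$. Hence in $Q a_0 T_{\tau_0} \cdots a_j T_{\tau_j} \iota x$ we can move $Q$ to the right until it meets $E_p$. This proves the bound on elementary tensors, which suffices for the projective norm.
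\end{proof}

\section{Nontriviality along a chain}

This section makes no reference to the algebra $A$. We first isolate the property to be carried through the induction.

\begin{definition}
Let $j, r \geq 0$. A $j$-family $\Phi$ in $F_r$ \emph{escapes} if for all $p \geq 1$ and $\eps > 0$ there is $q$ such that $|\Phi_s(\vec\tau)| \leq \eps$ whenever $\min s \geq q$ and $\vec\tau$ is a $(p,q)$-test.
\end{definition}

If some $q$ works, then so does every larger one. Hence the escaping $j$-families in $F_r$ form a vector space. We apply $\partial$ to families pointwise, so that it commutes with $\delta$.

\begin{lemma}\label{lem:escape}
Let $\Phi$ be an escaping $j$-family in $F_r$.
\begin{enumerate}
\item If $r \geq 1$, then $\partial\Phi$ escapes.
\item If $j \geq 1$ and $\Phi$ is coherent, then $\Phi$ is trivialized by an escaping $(j-1)$-family in $F_r$.
\end{enumerate}
\end{lemma}

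\begin{proof}
For (1), note that inserting $\one_m$ with $m \geq q$ into a $(p,q)$-test gives another $(p,q)$-test. So if $q$ works for $\Phi$, $p$ and $\eps$, it works for $\partial\Phi$, $p$ and $(r+1)\eps$.

For (2), define
\[
\Psi_s(\vec\tau) = (-1)^j \lim_{l \to \mathcal{U}} \Phi_{s \cup \{l\}}(\vec\tau) \qquad (|s| = j).
\]
This is a bounded family in $F_r$. It escapes, because $s$ is nonempty and so $\min(s \cup \{l\}) = \min s$ for large $l$. If $|s| = j+1$ and $l > \max s$, coherence at $s \cup \{l\}$ gives
\[
\Phi_s = (-1)^j \sum_{i=0}^{j} (-1)^i \Phi_{s^i \cup \{l\}} .
\]
Taking the limit along $\mathcal{U}$ we get $\Phi = \delta\Psi$.
\end{proof}

\begin{definition}
An \emph{$n$-ladder} is a sequence $\Phi^{-1}, \Phi^0, \dots, \Phi^n$ such that $\Phi^{-1} = 1 \in F_{-1}$ and, for $0 \leq j \leq n$, $\Phi^j$ is an escaping $j$-family in $F_j$ with $\partial\Phi^j = \delta\Phi^{j-1}$. We say that $N(n)$ holds if $\delta\Phi^n \neq 0$ for every $n$-ladder.
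\end{definition}

\begin{remark}
For any $n$-ladder, $\delta\Phi^n$ is a coherent family of cycles of $F_n$. Adding an escaping family of cycles to $\Phi^n$ gives another $n$-ladder. So $N(n)$ is a nontriviality statement: no escaping family of cycles trivializes $\delta\Phi^n$.
\end{remark}

\subsection{Base case}

\begin{lemma}\label{lem:base}
$N(0)$ holds.
\end{lemma}

\begin{proof}
Suppose that $\delta\Phi^0 = 0$. Then $\Phi^0$ is constant, with value some $f \in F_0 = c_0^*$. Since $\Phi^0$ escapes, $f$ vanishes on every finitely supported vector, and so $f = 0$. But $\partial f = \Phi^{-1}_\emptyset = 1$.
\end{proof}

\subsection{Induction step}

\begin{lemma}\label{lem:step}
If $n \geq 1$ and $N(n-1)$ holds, then $N(n)$ holds.
\end{lemma}

\begin{proof}
Suppose that $\Phi^{-1}, \dots, \Phi^n$ is an $n$-ladder with $\delta\Phi^n = 0$. By Lemma \ref{lem:escape}(2), there is an escaping $(n-1)$-family $\Psi$ in $F_n$ with $\delta\Psi = \Phi^n$. Let
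\[
\widetilde\Phi = \Phi^{n-1} - \partial\Psi .
\]
This family escapes by Lemma \ref{lem:escape}(1), and $\partial\widetilde\Phi = \partial\Phi^{n-1}$ by Lemma \ref{lem:complex}. So replacing $\Phi^{n-1}$ with $\widetilde\Phi$ and dropping $\Phi^n$ gives an $(n-1)$-ladder. However,
\[
\delta\widetilde\Phi = \delta\Phi^{n-1} - \partial\delta\Psi = \delta\Phi^{n-1} - \partial\Phi^n = 0,
\]
contradicting $N(n-1)$.
\end{proof}

Together with Proposition \ref{prop:transfer}, the last two lemmas give the following.

\begin{theorem}\label{thm:ladder}
$N(n)$ holds for every $n$. In particular, under the hypothesis of Proposition \ref{prop:transfer}, the associated families $\langle \Phi_s \mid s \in [\omega]^{j+1} \rangle$, for $0 \leq j \leq n$, cannot all escape.
\end{theorem}

\section{Diffuse states and finite-rank projections}

We now produce a module for which every truncation gives rise to escaping families. Call a state $\varphi$ on $A$ \emph{diffuse for} a unitary $v \in A$ if $\varphi(v^* a v) = \varphi(a)$ for all $a \in A$, and the measure on $\mathbb{T}$ that represents $g \mapsto \varphi(g(v))$ has no atoms.

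\begin{lemma}\label{lem:state}
If $A$ contains a self-adjoint element with uncountable spectrum, then it has a state that is diffuse for some unitary.
\end{lemma}

\begin{proof}
Let $h$ be such an element, scaled so that $\|h\| \leq 1$, and let $v = e^{ih}$. The spectrum of $v$ is an uncountable compact subset of $\mathbb{T}$, so it carries an atomless probability measure. This is a state on $C^*(v)$. Its extensions to states on $A$ form a nonempty weak* compact convex set, which is preserved by the continuous affine map $\varphi \mapsto \varphi(v^* \cdot v)$. The Markov--Kakutani theorem provides a fixed point.
\end{proof}

\begin{theorem}\label{thm:diffuse}
Let $\varphi$ be a state on $A$ that is diffuse for $v$, and let $H$ be its GNS space. Then $\hd_A H = \infty$.
\end{theorem}

\begin{proof}
Let $\xi$ be the cyclic vector, and let $\mu$ be the measure on $\mathbb{T}$ given by $\varphi$ and $v$. By the invariance of $\varphi$, the formula $R(a\xi) = av\xi$ defines a unitary operator $R$ on $H$. It commutes with $A$, and $R^k \xi = v^k \xi$ for all $k \in \mathbb{Z}$. Hence
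\begin{equation}\label{eq:central}
g(R)\xi = g(v)\xi \qquad (g \in C(\mathbb{T})).
\end{equation}
For a Borel set $e \subseteq \mathbb{T}$, let $R_e$ be the corresponding spectral projection of $R$. It commutes with $A$, so
\[
\|R_e a\xi\| \leq \|a\| \|R_e \xi\| = \|a\| \mu(e)^{1/2}.
\]
Since $\mu$ has no atoms and $A\xi$ is dense, for every finite-rank projection $E$ we have
\begin{equation}\label{eq:diffuse}
\sup\{ \|R_e E\| \mid e \text{ is an arc of length at most } \lambda \} \longrightarrow 0 \quad \text{as } \lambda \to 0 .
\end{equation}

Suppose, towards a contradiction, that $\theta$ is an $n$-truncation of $H$, and let $C = \max_j \|\theta_j\|$. We apply Section 3 with $X = H$, $\iota = \mathrm{id}$ and the chain
\[
\nu_l = \frac{1}{l+1} \sum_{k=0}^{l} \delta_{v^k}.
\]
Fix $j \leq n$. The elements $a \in A$ such that
\begin{equation}\label{eq:commute}
\sup\{ \|a\sigma_s - \sigma_s a\| \mid |s| = j+1, \ \min s \geq q \} \longrightarrow 0 \quad \text{as } q \to \infty
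\end{equation}
form a closed subalgebra. It contains $v$ and $v^*$ by Lemma \ref{lem:sigma}, as $\|v^{\pm 1}\nu_l - \nu_l\|_1 \leq 2/(l+1)$. So \eqref{eq:commute} holds for every $a \in C^*(v)$.

Next we choose the projections. There are countably many $z_s$, and each is the sum of a series of elementary tensors. Hence there is a separable unital C*-subalgebra $A_0$ containing $v$ such that the factors of all these tensors lie in $A_0$ and in $H_0 = \overline{A_0 \xi}$. The subspace $H_0$ is invariant under $A_0$, $R$ and $R^*$, and so under each $R_e$. Let $\langle \eta_k \mid k<\omega \rangle$ be dense in $H_0$, and let $\mathcal{P}_m$ be the partition of $\mathbb{T}$ into $2^m$ half-open dyadic arcs. Let $E_m$ be the projection onto
\[
\operatorname{span}\{ R_e \eta_k \mid e \in \mathcal{P}_m, \ k < m \}.
\]
These projections have finite rank and increase from $0$ to the projection onto $H_0$. In particular, they exhaust every $z_s$. If $r \leq m$ and $e \in \mathcal{P}_r$, then $R_e$ preserves the range of $E_m$, and therefore commutes with $E_m$.

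By Theorem \ref{thm:ladder}, the proof will be complete once we establish the following.

\medskip
\noindent\textbf{Claim.} For each $0 \leq j \leq n$, the associated family $\langle \Phi_s \mid s \in [\omega]^{j+1} \rangle$ escapes.
\medskip

Fix $p$ and $\eps$. By \eqref{eq:diffuse}, there is $r \geq 2$ such that $\|R_e E_p\| \leq \eps$ whenever $e$ is the union of two adjacent arcs of $\mathcal{P}_r$. Let $e_1, \dots, e_M$ list these unions. Their interiors cover $\mathbb{T}$, so there are real continuous functions $g_1, \dots, g_M$ such that $\sum_k g_k^2 = 1$ and $g_k$ vanishes off $e_k$. Put $b_k = g_k(v)$. By \eqref{eq:central},
\begin{equation}\label{eq:pieces}
R_{e_k} b_k \xi = b_k \xi, \qquad \sum_k \|b_k \xi\|^2 = 1 .
\end{equation}
By \eqref{eq:commute}, we can choose $q \geq r$ such that $\sum_k \|b_k \sigma_s - \sigma_s b_k\| \leq \eps$ whenever $|s| = j+1$ and $\min s \geq q$.

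Take such an $s$ and a $(p,q)$-test $\vec\tau$, and consider the operator
\[
S = \Gamma_{\vec\tau}\, \theta_j\, \sigma_s : H \to H .
\]
Since $\Gamma_{\vec\tau}$ and $\theta_j$ are module maps, $\sum_k \|b_k S - S b_k\| \leq C\eps$. Lemma \ref{lem:estimate}, applied to $Q = R_{e_k}$, gives $\|R_{e_k} S\| \leq C\eps$. Using $\sum_k b_k^2 = 1$ and \eqref{eq:pieces}, we obtain
\begin{align*}
|\Phi_s(\vec\tau)| = |\langle S\xi, \xi\rangle|
&= \Big| \sum_k \langle b_k S \xi, b_k \xi \rangle \Big| \\
&\leq C\eps + \sum_k |\langle R_{e_k} S b_k \xi, b_k \xi \rangle| \\
&\leq C\eps + C\eps \sum_k \|b_k \xi\|^2 = 2C\eps .
\end{align*}
This proves the claim. So $H$ has no $n$-truncation for any $n$, and Lemma \ref{lem:truncation} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Pass to the unitization if necessary, and combine Lemma \ref{lem:state} with Theorem \ref{thm:diffuse}. The statement about $\db A$ follows from $\dg A \leq \db A$.
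\end{proof}

\begin{remark}
Theorem \ref{thm:diffuse} identifies explicit modules of infinite dimension. Among them are $L^2[0,1]$ over either $C[0,1]$ or $L^\infty[0,1]$, and $L^2(M)$ over any $\mathrm{II}_1$ factor $M$.
\end{remark}

\section{Scattered spaces and compact operators}

Scattered compact spaces carry no atomless measures. If the height is infinite, we can imitate one by uniform measures on finite binary trees, chosen after the truncation is known.

\begin{theorem}\label{thm:height}
Let $K$ be a compact Hausdorff space such that $K^{(D)} \neq \emptyset$ for all $D < \omega$. Then $\dg C(K) = \infty$.
\end{theorem}

\begin{proof}
A compact space that is not scattered maps onto $[0,1]$ (see \cite{Sem}), and then the Main Theorem applies. So assume that $K$ is scattered, and hence zero-dimensional. Write $A = C(K)$.

\medskip
\emph{The modules.} Fix $D \geq 1$. We choose points $x_t$ and clopen sets $U_t$, for $t \in \omega^{\leq D}$, such that $U_t \cap K^{(D - |t|)} = \{x_t\}$ and, if $|t| < D$:
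\begin{itemize}
\item the sets $U_{t^\frown i}$, for $i < \omega$, are pairwise disjoint subsets of $U_t$;
\item the points $x_{t^\frown i}$ converge to $x_t$.
\end{itemize}
Start from an isolated point of $K^{(D)}$. Given $x_t$ and $U_t$ with $|t| < D$, the only accumulation point of the compact set $U_t \cap K^{(D-|t|-1)}$ is $x_t$. So any sequence of distinct isolated points of this set converges to $x_t$. We take one as $\langle x_{t^\frown i} \mid i<\omega\rangle$ and choose the sets $U_{t^\frown i}$ by recursion on $i$.

Let $e_t$ be the characteristic function of $U_t$. Let $\mathcal{M}_D$ be the set of Radon probability measures $\mu$ with $\mu(U_t) \leq 2^{-|t|}$ for all $t$. It contains the uniform measure on $\{x_t \mid t \in 2^D\}$. Let $X_D$ be the Hausdorff completion of $A$ for the seminorm
\[
\|x\|_D = \sup_{\mu \in \mathcal{M}_D} \|x\|_{L^2(\mu)} .
\]
Then $X_D$ is a module, $\xi = 1$ is a unit vector in it, and $\|e_t \xi\|_D \leq 2^{-|t|/2}$.

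Suppose that $\dg A \leq n$. Then the $\ell_1$-sum of the modules $X_D$ has an $n$-truncation. Composing it with the maps induced by the inclusion of $X_D$ and the projection onto $X_D$, we get an $n$-truncation $\theta^D$ of each $X_D$. Moreover, $\|\theta^D_j\| \leq C$ for a constant $C$ independent of $D$ and $j$.

\medskip
\emph{The finite chains.} For each $D$ we choose, by recursion on $l \leq D$, a set $L_l \subseteq \omega^l$, an average $\nu_l$, and clopen sets $W_t$ with $x_t \in W_t \subseteq U_t$ for $t \in L_l$. Let $L_0 = \{\emptyset\}$.

Suppose that $L_0, \dots, L_l$ are known. Let $\nu_l$ be the uniform measure on the finite group generated by the unitaries $1 - 2e_t$, for $t \in L_0 \cup \dots \cup L_l$. This determines $z_s$ for every $s$ with $\max s = l$ and $|s| \leq n+1$. For each of these finitely many $s$, pick a finite sum $z_s'$ of elementary tensors of locally constant functions with $\|z_s - z_s'\| \leq 1/D$.

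For $t \in L_l$, choose $W_t$ so small that all the functions just picked are constant on it. If $l > 0$, we also require it to be contained in $W_{t \restriction (l-1)}$. Finally, if $l < D$, form $L_{l+1}$ by taking, for each $t \in L_l$, exactly two nodes $t^\frown i$ with $x_{t^\frown i} \in W_t$.

Let $\mu$ be the uniform measure on $\{x_t \mid t \in L_D\}$. For $t \in \omega^l$ we have $\mu(W_t) = \mu(U_t) = 2^{-l}$ if $t \in L_l$, and $\mu(U_t) = 0$ otherwise. Hence $\mu \in \mathcal{M}_D$, and the natural map $\iota : X_D \to H = L^2(\mu)$ is contractive. For $1 \leq m \leq D$, let $E_m$ be the projection onto the span of $\{e_t \mid t \in L_m\}$. Let $E_0 = 0$, and let $E_m = E_D = \mathrm{id}$ for $m > D$. We write $\Phi^D_s$, for $s \subseteq [0,D]$, for the associated families. They are bounded by $C$ and satisfy the identities of Proposition \ref{prop:transfer}.

\medskip
\emph{Two estimates.} First, let $1 \leq p \leq q \leq \min s$, and let $\vec\tau$ be a $(p,q)$-test. Put $S = \Gamma_{\vec\tau}\, \theta^D_j\, \sigma_s : X_D \to H$, where $|s| = j+1$. For $t \in L_q$, Lemma \ref{lem:sigma} shows that $S e_t = e_t S$. Multiplication by $e_t$ on $H$ commutes with $A$ and with $E_m$ for $m \geq q$, and $\|e_t E_p\| = 2^{(p-q)/2}$. So $\|e_t S\| \leq C 2^{(p-q)/2}$ by Lemma \ref{lem:estimate}. Since $|L_q| = 2^q$, and both $e_t\xi$ and $e_t\iota\xi$ have norm at most $2^{-q/2}$,
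\begin{equation}\label{eq:first}
|\Phi^D_s(\vec\tau)| = \Big| \sum_{t \in L_q} \langle e_t S e_t \xi, e_t \iota\xi \rangle \Big| \leq C\, 2^{(p-q)/2}.
\end{equation}

Second, let $l = \max s$, and let $\vec\tau$ be a tuple from the unit ball of $c_0$ in which some entry $\tau_i$ vanishes on $[0,l]$. The functions occurring in $z_s'$ are $\mu$-almost everywhere constant on each $U_t$ with $t \in L_l$. They therefore lie in the range of $E_{l+1}$, and multiplication by them preserves it. This range is also preserved by every $T_\tau$, and it is annihilated by $T_{\tau_i}$. Hence $\Gamma_{\vec\tau} z_s' = 0$, and
\begin{equation}\label{eq:second}
|\Phi^D_s(\vec\tau)| \leq 1/D .
\end{equation}

\medskip
\emph{The limit.} Let $\Phi_s(\vec\tau) = \lim_{D \to \mathcal{U}} \Phi^D_s(\vec\tau)$, and let $\Phi_\emptyset = 1$. These families are bounded by $C$, they escape by \eqref{eq:first}, and the one of degree $n$ is coherent.

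It remains to see that $\partial$ commutes with this limit. Let $l = \max s$. By \eqref{eq:second}, $\partial_i \Phi^D_s$ is within $1/D$, in norm, of the form obtained from $\Phi^D_s$ by inserting $\one_{l+1}$ in position $i$. Also by \eqref{eq:second}, $\partial_i \Phi_s$ is exactly the form obtained from $\Phi_s$ in that way. So $\partial\Phi_s$ is the pointwise limit of $\partial\Phi^D_s$ along $\mathcal{U}$, and thus $\partial\Phi_s = \sum_i (-1)^i \Phi_{s^i}$. We have obtained an $n$-ladder that contradicts $N(n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:metrizable}]
If $K$ is finite, then $C(K)$ is a projective bimodule. The third case is Theorem \ref{thm:height}. In the second case, $\dg C(K) \geq 2$ by the global dimension theorem, and $\db C(K) \leq 2$ by Proposition \ref{prop:finiteheight} below.
\end{proof}

For bimodules, escaping is easier to arrange.

\begin{proposition}
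The algebra $\mathcal{K}(\ell_2)$ of compact operators has infinite bidimension.
\end{proposition}

\begin{proof}
Let $A = \mathcal{K}(\ell_2) + \mathbb{C}1$, and suppose that $\theta$ is an $n$-truncation of $X = A$ by bimodule maps. Let $\langle f_m \mid m<\omega \rangle$ be the standard basis of $H = \ell_2$. Take $\xi = 1$ and $\iota a = a f_0$, and let $E_m$ be the projection onto the first $m$ basis vectors. Let $G_l \subseteq A$ be the group of unitaries that permute $f_0, \dots, f_l$ and fix the other basis vectors, and let $\nu_l$ be the uniform measure on $G_l$.

The formula $a_0 \otimes \dots \otimes a_{j+1} \mapsto a_0 T_{\tau_0} \cdots a_j T_{\tau_j} a_{j+1}$ defines a bimodule map $B_j(A) \to \mathcal{B}(\ell_2)$. If $S$ is the image of $z_s$ under this map, then $\Phi_s(\vec\tau) = \langle S f_0, f_0 \rangle$.

Suppose that $\vec\tau$ is a $(p,q)$-test and $\min s \geq q$. One of the $T_{\tau_i}$ has trace norm at most $p$, so $S$ has trace norm at most $p\|\theta_j\|$. For $w \in G_q$, Lemma \ref{lem:sigma} gives $w\sigma_s(1) = \sigma_s(w) = \sigma_s(1)w$. Hence $S$ commutes with $G_q$, and its first $q+1$ diagonal entries are equal. It follows that $|\Phi_s(\vec\tau)| \leq p\|\theta_j\|/(q+1)$. So all the associated families escape, contradicting Theorem \ref{thm:ladder}.
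\end{proof}

\begin{remark}
We have not determined the global dimension of $\mathcal{K}(\ell_2)$, as the last proof uses both module actions. Nor do our results cover $C(K)$ when $K$ is nonmetrizable and of finite height.
\end{remark}

\section{Appendix: spaces of finite height}

The upper bound needed for Corollary \ref{cor:metrizable} is known (see \cite{Tab}), and we recall an argument for convenience. It uses two classical facts about a compact metrizable space $K$. Every closed ideal of $C(K)$ is a projective module (Helemskii, see \cite{Hel89}), and every closed ideal is a complemented subspace (the Borsuk--Dugundji theorem, see \cite{Sem}).

\begin{proposition}\label{prop:finiteheight}
If $K$ is compact and metrizable and $K^{(D)} = \emptyset$ for some $D<\omega$, then $\db C(K) \leq 2$.
\end{proposition}

\begin{proof}
Let $I_j$ be the ideal of functions vanishing on $K^{(j)}$, so that $0 = I_0 \subseteq \dots \subseteq I_D = C(K)$. The quotient $Y_j = I_{j+1}/I_j$ is $c_0(K^{(j)} \setminus K^{(j+1)})$. By the two facts above,
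\[
0 \to I_j \to I_{j+1} \to Y_j \to 0
\]
is an admissible projective resolution of $Y_j$, both as a left and as a right module. Its tensor square is an admissible projective bimodule resolution of $Y_j \pten Y_j$ of length $2$.

The map $e_x \mapsto e_x \otimes e_x$ on the unit vectors of $Y_j$ extends to a contractive bimodule map $Y_j \to Y_j \pten Y_j$, as one sees by averaging over signs. It is a right inverse to multiplication. So $Y_j$ is a bimodule direct summand of $Y_j \pten Y_j$, and has dimension at most $2$ as a bimodule. Having dimension at most $2$ is preserved by admissible extensions, so the same bound holds for each $I_j$, and in particular for $C(K)$.
\end{proof}

\end{document}
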